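\documentclass[12pt]{amsart}
\usepackage{mathrsfs,amssymb,hyperref}
\numberwithin{equation}{subsection}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\FFF}{\mathscr{F}}
\newcommand{\SSS}{\mathscr{S}}
\newcommand{\TTT}{\mathscr{T}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\RCD}{RCD}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
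\newtheorem{notation}[subsection]{Notation}
\newtheorem{example}[subsection]{Example}
\renewcommand\labelenumi{\rm (\roman{enumi})}

\title[Symmetric groups of birational self-maps]{Symmetric groups of birational self-maps\\ of Calabi--Yau and Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}
Prokhorov \cite{P} proved that $\Sym_8$ cannot act faithfully on a rationally connected threefold, and that $\Sym_7$ has only one such action up to birational conjugation. We study these two assertions in an arbitrary dimension $n$. In the first of them we also drop the assumption of rational connectedness.

The threefold found in \cite{P} is the member $X_{7,3}$ of the series
\begin{equation}\label{eq:X}
X_{k,m}=\Big\{\sum x_i=\sum x_i^2=\dots=\sum x_i^m=0\Big\}\subset\PP^{k-1}.
\end{equation}
Esser, Ji and Moraga \cite{EJM} showed that this series realizes the largest symmetric groups among quasismooth Fano weighted complete intersections. For an action of $\Sym_k$ on an arbitrary rationally connected variety they gave a bound for $k$ that is quadratic in $n$, and they expected the same bound for Calabi--Yau varieties. Koll\'ar and Zhuang \cite{KZ} obtained $k\le 4n+1$ in the rationally connected case. Their method needs $\chi(\OOO_X)\ne0$, so it gives nothing for smooth Calabi--Yau varieties of odd dimension. Our first result is an asymptotically optimal bound for a class containing both types of varieties.

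\begin{proposition}\label{main1}
For every $\delta>0$ there is $k_0$ with the following property. Let $X$ be a variety such that the base of its maximal rationally connected fibration has numerical Kodaira dimension zero. If $\Bir(X)$ contains $\Alt_k$ with $k\ge k_0$, then
\[
\dim X>(1-\delta)k.
\]
In particular, the largest symmetric group of birational self-maps of an $n$-dimensional Calabi--Yau variety has degree $(1+o(1))n$.
\end{proposition}

The base may be a point, so rationally connected varieties are included. Conjecturally, the result describes the source of all large symmetric actions.

\begin{corollary}\label{cor}
Assume that non-uniruled varieties of dimension $\le n$ have good minimal models. Let $\dim X=n\le(1-\delta)k$, where $k\ge k_0$, and let $\Alt_k\subset\Bir(X)$. Then $X$ has an equivariant dominant rational map to a variety of general type on which $\Alt_k$ acts faithfully.
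\end{corollary}

Our second result gives the exact bound in every dimension, together with the analogue of the uniqueness of $X_{7,3}$. It concerns actions for which a transposition fixes a divisor, as it does on the varieties \eqref{eq:X}. No embedding of $X$ is assumed.

\begin{proposition}\label{main2}
Let $\Sym_k$ act faithfully on a Fano variety $X$ of dimension $n\ge3$, so that a transposition fixes a divisor pointwise. Assume that $\Cl(X)$ is torsion free of rank $<k(k-3)/2$.
\begin{enumerate}
\item We have
\[
k\le n+\Big\lceil\tfrac12\big(1+\sqrt{8n+9}\big)\Big\rceil,
\]
and this bound is attained for every $n$.
\item If $n=m(m-1)/2$, $k=n+m+1$ and $\rk\Cl(X)<k-1$, then $X$ is equivariantly birational to $X_{k,m}$.
\end{enumerate}
\end{proposition}

We expect the bound in \ref{main2}(i) to hold for all rationally connected varieties, but we have not proved this. Also, our proof gives no value for $k_0$, so Proposition~\ref{main1} does not recover the three-dimensional results of \cite{P}.

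Proposition~\ref{main1} is proved by means of the heat flow of a K\"ahler metric with non-negative Ricci curvature. The proof of Proposition~\ref{main2}, given in Sect.~\ref{sect:refl}, is algebraic and independent of it. Sharpness is discussed in Sect.~\ref{sect:ex}.

\section{Preliminaries}
All varieties are defined over $\CC$.

\begin{notation}
\begin{itemize}
\item A Fano variety is a projective klt variety with ample $-K_X$. A Calabi--Yau variety is a projective variety with canonical singularities and $K_X\sim_\QQ0$.
\item On a Riemannian manifold of finite volume, $\mu$ is the normalized volume. Integrals and the norm $\|\cdot\|$ of $L^2$ refer to $\mu$.
\item $\Delta\le0$ is the Friedrichs Laplacian, $P_t=e^{t\Delta}$, and $p_t(x,y)$ is the heat kernel. We write $p_t(x)$ for the probability density $p_t(x,\cdot)$.
\item $Q_t=e^{-t(\nabla^*\nabla+\Ric)}$ is the Friedrichs semigroup on vector fields.
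\item $|\cdot|_{\rm op}$, $|\cdot|_{\rm HS}$, $|\cdot|_{\rm tr}$ are the operator, Hilbert--Schmidt and trace norms of a matrix.
\item $D(p\,|\,q)=\int p\log(p/q)$ is the relative entropy.
\end{itemize}
\end{notation}

We need the following analytic fact. Results of this type go back to Sz\'ekelyhidi \cite{Sz}, and the $\RCD$ property of singular K\"ahler--Einstein spaces is due to Guo, Song and Sturm \cite{GSS}. We give a direct proof of the version that we use.

\begin{proposition}\label{metric}
Let a finite group $G$ act on a projective klt variety $X$ of dimension $n$, where either $-K_X$ is ample or $K_X\sim_\QQ0$. Then the smooth locus $\Omega\subset X$ has a $G$-invariant K\"ahler metric of finite volume with $\Ric\ge0$ such that:
\begin{enumerate}
\item $C_c^\infty(\Omega)$ is dense in $W^{1,2}(\Omega)$;
\item $\nabla P_t=Q_t\nabla$, and $\|\Hess u\|\le\|\Delta u\|$ on the domain of $\Delta$;
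\item the metric completion of $\Omega$ is a compact $\RCD(0,2n)$ space.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta$ be the Fubini--Study form of an equivariant embedding, pluri-anticanonical in the Fano case. There is an invariant adapted measure $\mu$ whose Ricci form is a non-negative multiple of $\theta$. By \cite{EGZ} and \cite[Appendix B]{BBEGZ}, the equation $\omega^n=\mathrm{const}\cdot\mu$ has a unique solution $\omega\in[\theta]$ with bounded potential, and it is a K\"ahler form on $\Omega$. By uniqueness it is $G$-invariant. By \cite[Theorem 1.2]{CC}, a metric with bounded potential, with the volume density of a klt adapted measure, and with Ricci curvature bounded below dominates a positive multiple of $\theta$. Thus $\theta\le C\omega$.

For smooth $X$ the assertions are classical. Otherwise choose homogeneous forms $s_j$ of equal degree cutting out $X\setminus\Omega$, and put $\ell=\log\sum|s_j|^2-C_0$. Then $\ell\in L^1$, $e^\ell|\nabla\ell|^2\le C$ and $\Delta\ell\ge-C$. Take $C_0$ so large that $\ell\le-2$ and $g:=\Delta\ell-\ell\ge0$. The flux of $\nabla\ell$ through a level set is bounded. By the coarea formula, cut-off functions of the form $\eta_j=\eta(\ell/j)$ satisfy $\|\nabla\eta_j\|\to0$. This gives (i) and $P_t1=1$.

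On a log resolution of the ideal $(s_j)$ we have $dd^c\ell+a\theta=\beta+[E]$, where $\beta$ is smooth and semipositive and $E$ is exceptional. Since $\omega$ has bounded potential,
\[
\int_\Omega\beta\wedge\omega^{n-1}=[\beta]\cdot[\theta]^{n-1}=a[\theta]^n .
\]
Hence $\Delta\ell\in L^1$ and $\int\Delta\ell=0$.

\smallskip\noindent
\textbf{Step 1.} \emph{If $u$ is smooth and $u,\bar\partial u\in L^2$, then $\partial u\in L^2$.}
Put $R=(1-\Delta)^{-1}$. The maximum principle gives $Rg\le-\ell$. Both sides have the same integral, so they are equal. Therefore the functions $\psi_j=\ell+R(\eta_jg)$ satisfy
\[
\psi_j\le0,\qquad\psi_j\le\ell+C_j,\qquad\Delta\psi_j\ge\psi_j,
\]
and they tend to $0$ locally smoothly. For compactly supported $\xi$, integration by parts gives
\[
\int e^{\psi_j}|\partial\xi+\xi\partial\psi_j|^2
=\int e^{\psi_j}\big(|\bar\partial\xi|^2-\tfrac12|\xi|^2\Delta\psi_j\big)
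\le\int e^{\psi_j}|\bar\partial\xi|^2+\|\xi\|^2.
\]
Take $\xi=u\,\eta(\ell+t)$. Since $e^{\psi_j}|\nabla\ell|^2$ is bounded, we can let $t\to\infty$. Then let $j\to\infty$ and apply Fatou's lemma.

\smallskip\noindent
\textbf{Step 2.} \emph{Let $f\in C_c^\infty(\Omega)$ be real and $u=(1-\Delta/2)^{-1}f$. Then $\nabla^{0,1}\bar\partial u\in L^2$.}
Following Demailly \cite{D}, we use the complete K\"ahler metrics
\[
\omega_\epsilon=\omega+\epsilon\big(C\theta-dd^c\log(-\ell)\big)
\]
while keeping the measure $\mu$ fixed. Solve $(1+\bar\partial_\epsilon^*\bar\partial)u_\epsilon=f$, where $\bar\partial$ has its maximal domain. The norms of $u_\epsilon$, $\bar\partial u_\epsilon$ and $\bar\partial^*_\epsilon\bar\partial u_\epsilon$ are at most $\|f\|$. Since the Ricci form of $\mu$ is semipositive, the Bochner--Kodaira formula gives
\[
\|\nabla^{0,1}_\epsilon\alpha\|_\epsilon^2\le\|\bar\partial\alpha\|_\epsilon^2+\|\bar\partial_\epsilon^*\alpha\|^2
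\]
for compactly supported $(0,1)$-forms. By completeness this extends to $\alpha=\bar\partial u_\epsilon$. A subsequence of $u_\epsilon$ converges locally smoothly to a solution $u'$ of $(1-\Delta/2)u'=f$ with $u',\bar\partial u',\nabla^{0,1}\bar\partial u'\in L^2$. By Step~1 and (i), $u'=u$.

\smallskip\noindent
\textbf{Step 3.} Write $H=\Hess u=A+B$, where $A$ commutes and $B$ anticommutes with the complex structure. By Step~2, $B\in L^2$. The eigenvalues of $A$ come in equal pairs and their sum is $\Delta u$. It follows that, for some $c>0$,
\[
|H|^2-2|H|_{\rm op}^2\ge c|H|^2-C\big(|B|^2+(\Delta u)^2\big).
\]
Put $w=|\nabla u|^2$ and $\Phi(w)=T\log(1+w/T)$. By Bochner's formula,
\[
\tfrac12\Delta\Phi(w)\ge\Phi'(w)\big(|H|^2-2|H|^2_{\rm op}+\Ric(\nabla u,\nabla u)+\langle\nabla u,\nabla\Delta u\rangle\big).
\]
Multiply by $\eta_j^2$ and integrate. Since $w\Phi'(w)\le T$, the left-hand side is at most $\frac c2\int\eta_j^2\Phi'|H|^2+CT\|\nabla\eta_j\|^2$. Letting $j\to\infty$ and then $T\to\infty$, we get $H\in L^2$ and $\Ric(\nabla u,\nabla u)\in L^1$.

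Thus $\nabla u$ is in the form domain of $\nabla^*\nabla+\Ric$, and this operator sends it to $-\nabla\Delta u\in L^2$. So $\nabla$ intertwines the two resolvents, hence the two semigroups, and $\|H\|\le\|\Delta u\|$. By density we get (ii).

For $u=P_tf$ we now have $|\nabla u|\le P_t|\nabla f|$, so $|\nabla u|^2\in W^{1,2}$. Hence the pointwise inequality
\[
\tfrac12\Delta|\nabla u|^2\ge(\Delta u)^2/2n+\langle\nabla u,\nabla\Delta u\rangle
\]
can be integrated by parts against any bounded non-negative function in $W^{1,2}$. By density, the weak Bochner inequality $\mathrm{BE}(0,2n)$ holds. By (i) the Cheeger energy of the completion is the Dirichlet energy, and functions with $|\nabla u|\le1$ are $1$-Lipschitz. These properties characterize $\RCD(0,2n)$ spaces \cite{AGS,EKS}. By the Bishop--Gromov inequality, such a space of finite measure is compact.
\end{proof}

We shall use the following standard consequences. For (i) see \cite{Gu}, for (ii)--(iv) see \cite{AGS,BGL}, and for (v) see \cite{J} and the Laplacian comparison theorem.

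\begin{lemma}\label{heat}
In the setting of Proposition~\ref{metric} the following hold.
\begin{enumerate}
\item $Q_t$ is complex linear, and $Q_tv(x)=\int K_t(x,z)v(z)p_t(x,z)\,d\mu(z)$ with $|K_t|_{\rm op}\le1$.
\item $2t|\nabla P_tf|^2\le P_tf^2-(P_tf)^2$. Equivalently, for $v\in T_x\Omega$ we have $\int(\partial_vp_t(x))^2/p_t(x)\le|v|^2/2t$.
\item With respect to $p_t(x)$, a $1$-Lipschitz function has variance $\le2t$. It deviates from its mean by $r$ or more with probability $\le2e^{-r^2/4t}$.
\item $P_t\log f(y)\le\log P_tf(z)+d(y,z)^2/4t$ for $f>0$.
\item $\int|\nabla p_t(x)|^2/p_t(x)\le n/t$, \ $\int d(x,\cdot)^2p_t(x)\le4nt$, and
\[
p_{t/2}(y,y)\le2^ne^{d(x,y)^2/2t}p_t(x,y).
\]
\end{enumerate}
\end{lemma}

\section{Main reduction}

\begin{proposition}\label{red}
Let $X$ be as in Proposition~\ref{main1} and let $G=\Alt_k\subset\Bir(X)$, $k\ge5$. Then $G$ acts faithfully on a projective klt variety $X'$ with $\dim X'\le\dim X$ such that $-K_{X'}$ is ample or $K_{X'}\sim_\QQ0$.
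\end{proposition}

\begin{proof}
The maximal rationally connected fibration $X\dashrightarrow Z$ is equivariant. Since $G$ is simple, it acts faithfully on $Z$ or on a general fiber.

A rationally connected $G$-variety is equivariantly birational to a $G$-Mori fiber space \cite{P2}. The group acts faithfully on its general fiber, which is a Fano variety, or on its base, which is rationally connected of smaller dimension. So this case follows by induction.

Suppose that $G$ acts faithfully on $Z$. We may assume that $Z$ is smooth and projective and that the action is regular. Write $K_Z$ as the pull-back of $K_{Z/G}+B$. Then $(Z/G,B)$ is a $\QQ$-factorial klt pair of numerical Kodaira dimension zero. By \cite{Go} it has a minimal model $(Y,B_Y)$ with $K_Y+B_Y\sim_\QQ0$. Take for $X'$ the normalization of $Y$ in $\CC(Z)$.
\end{proof}

\section{Displacement of $3$-cycles}
In this section $\Omega$ is as in Proposition~\ref{metric}, with the metric scaled arbitrarily, and $C$ denotes absolute constants. Put
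\[
\rho_t(x,x')=\tfrac12\int|p_t(x)-p_t(x')|,\qquad\rho_t^\sigma(x)=\rho_t(x,\sigma x)\quad(\sigma\in G).
\]
The pseudo-metric $\rho_t$ is $G$-invariant and non-increasing in $t$. It is the supremum of $P_tf(x)-P_tf(x')$ over $0\le f\le1$. By \ref{heat}(ii) these functions $P_tf$ are $(8t)^{-1/2}$-Lipschitz. Hence $\rho^\sigma_t$ is $t^{-1/2}$-Lipschitz.

\begin{lemma}\label{overlap}
\begin{enumerate}
\item If $\rho_t(x,x')\le1-\beta$, then
\[
\rho_{t+s}(x,x')^2\le2(t/s)\log(4/\beta).
\]
\item If $\rho_t(x,x')\le1/4$, then $D(p_{2t}(x)\,|\,p_{2t}(x'))\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $0\le f\le1$. The measures $p_t(x)$ and $p_t(x')$ have a common part of mass $\beta$. If $4e^{-2sr^2/t}<\beta$, then by \ref{heat}(iii) some value of $P_sf$ is within $r$ of both $P_{t+s}f(x)$ and $P_{t+s}f(x')$.

(ii) Put $f=p_{2t}(x)/p_{2t}(x')$ and $E=\{P_tf\le2\}$. The set $E$ has measure $\ge1/2$ for $p_t(x')$, hence $\ge1/4$ for $p_t(x)$. The variance bound gives $\int d(\cdot,E)^2p_t(x)\le10t$. By \ref{heat}(iv), $P_t\log f\le\log2+d(\cdot,E)^2/4t$. Integrate this against $p_t(x)$.
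\end{proof}

The next lemma says that $\rho_t^\sigma(x)$ becomes small at about the same time for most $x$. Its proof uses a commutator estimate of the kind found in \cite{AT}.

\begin{lemma}\label{tight}
For every $\epsilon>0$ there is $T$, depending only on $\epsilon$, such that $\int\rho_1^\sigma\le1/2$ implies $\int\rho^\sigma_T\le\epsilon$.
\end{lemma}

\begin{proof}
Fix a smooth monotone function $\Phi$ equal to $0$ on $[0,2/3]$ and to $1$ on $[5/6,1]$. Put
\[
N_t=\Phi(\rho^\sigma_t),\quad a_t=\int N_t,\quad\varphi=N_t-a_t,\quad m_t=\mu\{2/3\le\rho_t^\sigma\le5/6\}.
\]
We claim that $\|\varphi\|^2\le Cm_t$.

Let $F=-\int_0^\infty P_s\varphi\,ds$ and $b=\nabla F$. The field $b$ is bounded and $\sigma$-invariant, $\dv b=\varphi$, and $\|\Hess F\|\le\|\varphi\|$. For $f\in C_c^\infty(\Omega)$ put $g=P_{t-s}f$ and $p=p_s(x)$. Integration by parts, which is justified by \ref{metric}(i),(ii), gives
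\[
\frac d{ds}\int p\,\langle b,\nabla g\rangle=-2\int\Hess F(\nabla p,\nabla g)-\int p\,\langle\nabla\varphi,\nabla g\rangle.
\]
Hence $|\langle b,\nabla P_tf\rangle-P_t\langle b,\nabla f\rangle|\le R\sup|f|$, where
\[
R(x)=\int_0^t\Big(2\int|\Hess F\cdot\nabla p_s(x)|+P_s|\nabla\varphi|(x)\Big)\frac{ds}{\sqrt{t-s}}.
\]
By the Cauchy--Schwarz inequality, the symmetry of $p_s$ and \ref{heat}(ii), the inner integral has $L^2$-norm in $x$ at most $\|\Hess F\|/\sqrt{2s}$. Therefore
\[
\|R\|\le C\big(\|\varphi\|+\sqrt t\,\|\nabla\varphi\|\big)\le C\big(\|\varphi\|+\sqrt{m_t}\big).
\]

The estimate for the commutator says that
\[
\langle b,\nabla_xp_t(x,y)\rangle+\dv_y\big(p_t(x,y)b\big)
\]
has $L^1$-norm in $y$ at most $R(x)$. Put $w=p_t(x,y)-p_t(\sigma x,y)$. For almost all $x$,
\[
\langle b,\nabla\rho_t^\sigma\rangle=\tfrac12\int\sgn(w)\langle b,\nabla_xw\rangle\,d\mu(y),
\qquad
\int\sgn(w)\dv_y(wb)=\int\dv_y(|w|b)=0.
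\]
So $|\langle b,\nabla\rho_t^\sigma\rangle|\le(R+R\circ\sigma)/2$. Thus
\[
\|\varphi\|^2=-\int\langle b,\nabla N_t\rangle\le C\sqrt{m_t}\,\|R\|,
\]
and the claim follows.

We obtain $a_t(1-a_t)=\|\varphi\|^2+\int N_t(1-N_t)\le Cm_t$, while $a_t\le3/4$ for $t\ge1$. By \ref{overlap}(i), $\rho_t^\sigma(x)\le5/6$ implies $\rho^\sigma_{16t}(x)<2/3$. Hence $\sum_jm_{2^j}\le4$. As $a_t$ is non-increasing, $a_{2^j}\le C/j$. So $\rho^\sigma_{2^j}<5/6$ outside a set of measure $C/j$. It remains to apply \ref{overlap}(i) once more.
\end{proof}

Now we use the group and the dimension. The passage from entropy to representations of small degree is in the spirit of \cite{Gow}.

\begin{lemma}\label{cluster}
Let $G=\Alt_k$ and $n\le k$, and assume that $\int\rho_1^\sigma\le1/2$ for $3$-cycles $\sigma$. For all $s,\epsilon>0$ there are $c>0$ and $k_1$, depending only on $s$ and $\epsilon$, such that the following holds for $k\ge k_1$. With probability $\ge1-\epsilon$, a pair $(x,i)\in\Omega\times\{1,\dots,k\}$ admits at least $ck^2$ three-cycles $\sigma$ that move $i$ and satisfy $\rho_s^\sigma(x)\le\epsilon$.
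\end{lemma}

\begin{proof}
By Lemma~\ref{tight}, choose $T$ so that $\mu\{\rho^\sigma_T>1/16\}\le\epsilon/2$. Let $I(x)$ consist of $1$, $2$ and all $i$ with $\rho_T^{(12i)}(x)\le1/16$. On average its complement has at most $\epsilon k/2$ elements. A $3$-cycle $\sigma$ on $I(x)$ is a product of at most four elements $(12i)^{\pm1}$, so $\rho^\sigma_T(x)\le1/4$.

Fix $x$ and a subset $J\subset I(x)$ of size $q\ge\epsilon k/2$. It suffices to show that a proportion at least $\beta(s,\epsilon)>0$ of the $3$-cycles on $J$ satisfy $\rho_s^\sigma(x)\le\epsilon$. Indeed, every such $J$ then contains an index with the required property.

Let $H_j$ be the alternating group on the first $j$ elements of $J$, and put $H=H_q$. Let $p_t^j$ be the average of $p_t(hx)$ over $h\in H_j$. Then
\[
D_t:=D(p_t(x)\,|\,p_t^q)=\sum_{j=3}^qD(p_t^{j-1}\,|\,p^j_t).
\]
The cosets of $H_{j-1}$ in $H_j$ are represented by $3$-cycles and the identity. So $D_{2T}\le4q$, by \ref{overlap}(ii) and the joint convexity of relative entropy. Moreover, by \ref{heat}(v),
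\[
-\frac{d}{dt}D_t=\int\frac{|\nabla p_t(x)|^2}{p_t(x)}-\int\frac{|\nabla p^q_t|^2}{p^q_t}\le\frac nt .
\]
Hence $D_t\le4q+n\log(2T/t)$ for $t\le2T$.

Put $f=\sqrt{p_t(x)}$. Let $\Gamma$ be the average of the orthogonal projections of $L^2$ onto the lines $\CC\,hf$, $h\in H$. Consider the $H$-invariant operator
\[
\mathscr H=-\tfrac t2\Delta+W,\qquad W(y)=\log\big(p_{t/2}(y,y)/p_t^q(y)\big).
\]
The Golden--Thompson inequality gives $\tr e^{-\mathscr H}\le\int p_t^q=1$. By the Gibbs variational principle and \ref{heat}(v),
\[
-\tr\Gamma\log\Gamma\le\langle f,\mathscr Hf\rangle\le\frac n8+D_t+n\log2+2n\le Lq,
\]
where $L=4+2\epsilon^{-1}(3+\log(2T/t))$.

Let $w_\pi$ be the trace of $\Gamma$ on the isotypic component of an irreducible representation $\pi$ of $H$. The eigenvalues of $\Gamma$ on this component are at most $1/\dim\pi$. So $\sum w_\pi\log\dim\pi\le Lq$, and the representations of dimension $\le e^{2Lq}$ have total weight $\ge1/2$.

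Each $\pi$ is the restriction, or one half of the restriction, of a representation of $\Sym_q$ with some Young diagram $\lambda$. The sum of all $3$-cycles acts on it by the scalar
\[
\sum_{(a,b)\in\lambda}(a-b)^2-\binom q2.
\]
If $r$ is the maximal length of a row or column of $\lambda$, then the hook formula gives $2\dim\pi\ge q!/(2r)^q$. Thus $\dim\pi\le e^{2Lq}$ implies $r\ge qe^{-2L}/C$. The sum over $\lambda$ is at least $(r-1)^3/3$. Consequently, for fixed $t$ and large $k$, the average of $\langle\sigma f,f\rangle$ over the $3$-cycles on $J$ is at least $2\beta$, where $\beta=e^{-6L}/C$.

So $\langle\sigma f,f\rangle\ge\beta$ for a proportion at least $\beta$ of them. For these, the Cauchy--Schwarz inequality gives $1-\rho^\sigma_t(x)\ge\beta^2/2$. Finally, $t\log(1/\beta)\to0$ as $t\to0$. By \ref{overlap}(i), a sufficiently small $t=t(s,\epsilon)$ gives $\rho_s^\sigma(x)\le\epsilon$.
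\end{proof}

\section{Proof of Proposition~\ref{main1}}
Assume the contrary. By Propositions~\ref{red} and~\ref{metric}, there are $\delta>0$ and a sequence of manifolds $\Omega$ with faithful actions of $\Alt_{k+2}$ such that $k\to\infty$ and $n\le(1-\delta)k$. For a $3$-cycle $\sigma$, the integral $\int\rho_t^\sigma$ decreases continuously from $1$ to $0$. We scale the metrics so that
\begin{equation}\label{eq:norm}
\int\rho_1^\sigma=1/2 .
\end{equation}

\begin{notation}
All objects below are sequences indexed by $k$, and constants do not depend on $k$. Limits and the symbol $o(\cdot)$ refer to a fixed non-principal ultrafilter. Sequences of functions bounded in $L^2$, modulo those whose norm tends to $0$, form a Hilbert space $\mathscr L$.

Let $G=\Alt_k$ and let $G_1$ be the stabilizer of $1$. For a $G_1$-invariant function $u$ put $u_i=g_*u$, where $g(1)=i$, and $\bar u=k^{-1}\sum u_i$. Similarly, a $G_1$-invariant vector field $v$ gives fields $v_1,\dots,v_k$. Its \emph{matrix} is the complex linear map $V(x)\colon\CC^k\to T_x\Omega$ with columns $v_i(x)$.

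We call $v$ \emph{bounded} if $|V|_{\rm op}\le C$ everywhere, and \emph{tame} if in addition $\|\nabla v\|\le C$. If $v$ is bounded and $t>0$, then $Q_tv$ is tame, by \ref{heat}(i) and the spectral theorem.
\end{notation}

\begin{lemma}\label{rank}
Let $v^1,\dots,v^a$ be tame, $w=\sum|v^\alpha|^2$ and $\chi=e^{-w}$. Then $\bar\chi\ge\delta$ in $\mathscr L$.
\end{lemma}

\begin{proof}
Let $V$, $V'$ be the matrices of two tame fields. Let $O$ be the off-diagonal part of $V^*V'$, with rows $O_i$. We show that $\|O_1\|\to0$.

We have $|O|_{\rm op}\le C$ and $\sum\|\nabla O_i\|^2\le Ck$. By symmetry $\|\nabla O_i\|\le C$. Put $Z=P_sO$. Then
\[
\|Z_i-O_i\|^2\le Cs,\qquad|Z|_{\rm op}\le C,\qquad|Z_j(x)-Z_j(\sigma x)|\le C\rho^\sigma_s(x).
\]
Fix $(x,i)$. By the bound on $|Z|_{\rm op}$, all but $o(k^2)$ pairs $(j,h)$ have the following property: the product $\langle Z_i(x),Z_j(x)\rangle$, and all entries of $Z(x)$ with both indices in $\{i,j,h\}$, have absolute value $\le k^{-1/4}$.

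If $(x,i)$ is as in Lemma~\ref{cluster}, then for one of these pairs the cycle $\sigma=(ijh)$ satisfies $\rho^\sigma_s(x)\le\epsilon$. By equivariance, $Z_j(\sigma x)$ is obtained from $Z_i(x)$ by permuting the entries $i,j,h$. Hence $|Z_i(x)-Z_j(x)|\le C\epsilon+o(1)$. Since these two rows are almost orthogonal, $|Z_i(x)|^2\le C\epsilon+o(1)$. Letting $\epsilon\to0$ and then $s\to0$, we get $\|O_1\|\to0$.

Let $M$ be the Hermitian Gram matrix of the $ak$ vectors $v_i^\alpha$. Let $M_0$ be its block diagonal part, with one $a\times a$ block for each $i$. We have shown that $\int|M-M_0|^2_{\rm HS}=o(k)$. The function $\phi(z)=1-e^{-z}$ is $1$-Lipschitz and subadditive on $[0,\infty)$. By the Hoffman--Wielandt inequality,
\[
\sum\phi(w_i)\le\tr\phi(M_0)\le\tr\phi(M)+\sqrt{ak}\,|M-M_0|_{\rm HS}.
\]
Since $\tr\phi(M)\le\rk M\le n\le(1-\delta)k$, the assertion follows.
\end{proof}

\begin{lemma}\label{const}
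Let $0\le f\le1$ be $G_1$-invariant, let $t>0$, and put $u=P_tf$. If $\int\langle\nabla u,v\rangle\to0$ for every bounded $v$, then $u_1=u_2$ in $\mathscr L$.
\end{lemma}

\begin{proof}
The norms $\|\nabla u\|$ and $\|\Delta u\|$ are bounded. Let $U$ be the matrix of $\nabla u$. The partial isometry in the polar decomposition of $U$ is the matrix of a bounded field. Hence $\int|U|_{\rm tr}=o(k)$. Let $\Pi(x)$ be the projection of $T_x\Omega$ onto the eigenspaces of $UU^*$ with eigenvalues $>1$. Then
\[
\rk_\CC\Pi\le|U|_{\rm tr},\qquad|(1-\Pi)U|^2_{\rm HS}\le|U|_{\rm tr}.
\]

Let $q(x,y)$ be the standard Gaussian density in $y\in\RR^k$ centered at $\bu(x)=(u_1(x),\dots,u_k(x))$. Put $q_s=P_sq(\cdot,y)$ and
\[
h(s)=-\iint q_s\log q_s,\qquad\text{so that}\qquad h'(s)=\iint|\nabla_xq_s|^2/q_s.
\]
The function $h'$ is non-increasing by \ref{heat}(i), and $h'(0)=k\|\nabla u\|^2\le Ck$. By \ref{heat}(ii) and the Cauchy--Schwarz inequality,
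\[
\int|\Pi\nabla_xq_s|^2/q_s\,dy\le\rk_\CC\Pi/s .
\]
For the complementary part we use the formula
\[
\nabla_xq_s(x,y)=\int K_s(x,z)U(z)\big(y-\bu(z)\big)\,q(z,y)\,p_s(x,z)\,d\mu(z).
\]
Again by the Cauchy--Schwarz inequality,
\begin{align*}
\int\frac{|(1-\Pi)\nabla_xq_s|^2}{q_s}\,dy
&\le\int|(1-\Pi(x))K_s(x,z)U(z)|^2_{\rm HS}\,p_s(x,z)\,d\mu(z)\\
&\le2|U(x)|_{\rm tr}+2\int|K_s(x,z)U(z)-U(x)|^2_{\rm HS}\,p_s(x,z)\,d\mu(z).
\end{align*}
The mean over $x$ of the last integral is at most
\[
2k\int\langle\nabla u,\nabla u-\nabla P_su\rangle\le2ks\|\Delta u\|^2.
\]
Thus $h'(s)\le Cks+o(k)$ for every $s>0$. Since $h(T)-h(0)\le sh'(0)+Th'(s)$ and $s$ is arbitrary, $h(T)-h(0)=o(k)$ for every fixed $T$.

Choose $(x,z)$ at random with density $p_T(x,z)$. Put $y=\bu(x)+g$, where $g$ is an independent standard Gaussian vector. Given $z$, the vector $y$ has density $q_T(z,\cdot)$, and $\nabla_y\log q_T=-\mathbb E[g\mid z,y]$. For $\hat\bu=\mathbb E[\bu(x)\mid z,y]$, the Euclidean logarithmic Sobolev inequality gives
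\[
\mathbb E|\hat\bu-\bu(x)|^2=k-\iint|\nabla_yq_T|^2/q_T\le2\big(h(T)-h(0)\big)=o(k).
\]
By symmetry, the function $e(x)=\mathbb E[|\hat u_2-u_2(x)|^2\mid x]$ has integral $o(1)$.

Take $\sigma=(123)$. Then $u_2(\sigma x)=u_1(x)$ and $|\bu(x)-\bu(\sigma x)|\le\sqrt3$. So the laws of $(z,y)$ given $x$ and given $\sigma x$ have a common part of mass $\ge c(1-\rho_T^\sigma(x))$, where $c>0$ is absolute. Therefore
\[
e(x)+e(\sigma x)\ge\tfrac c2\big(1-\rho^\sigma_T(x)\big)|u_1(x)-u_2(x)|^2.
\]
Hence $\lim\|u_1-u_2\|^2\le\lim\int\rho_T^\sigma$. By Lemma~\ref{tight} the right-hand side tends to $0$ as $T\to\infty$.
\end{proof}

\begin{lemma}\label{null}
Every tame field $v$ satisfies $\|v\|\to0$.
\end{lemma}

\begin{proof}
Let $\mathscr W$ be the set of all $w$ as in Lemma~\ref{rank}, directed by $w\preceq w+w'$. Since
\[
\|e^{-w}-e^{-w-w'}\|^2\le\int e^{-w}-\int e^{-w-w'},
\]
the decreasing net $e^{-w}$ converges in $\mathscr L$. We represent its limit $\chi$ by $G_1$-invariant functions with values in $[0,1]$. By Lemma~\ref{rank}, $\bar\chi\ge\delta$.

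Let $v$ be bounded, $t>0$ and $w_0\in\mathscr W$. Put $r=(w_0+|Q_tv|^2)^{1/2}$ and $w=\lambda^2r^2$ with $\lambda\ge1$. Then $w\succeq w_0$ and $\|\nabla r\|\le C$. We have
\[
\Big|\int\langle\nabla P_te^{-w},v\rangle\Big|=\Big|\int\langle\nabla e^{-w},Q_tv\rangle\Big|\le2\|\nabla r\|\cdot\|\lambda^2r^2e^{-\lambda^2r^2}\|.
\]
The distributions of $r$ converge to a probability measure on a compact interval. By dominated convergence for this measure, the limit of the right-hand side tends to $0$ as $\lambda\to\infty$. The operator $\nabla P_t$ has norm $\le t^{-1/2}$ and $w_0$ is arbitrary. Hence $\int\langle\nabla P_t\chi,v\rangle\to0$.

By Lemma~\ref{const}, $P_t\chi_1=P_t\chi_2$ in $\mathscr L$. Each $e^{-w}$ has bounded Dirichlet energy, so $P_t\chi\to\chi$ in $\mathscr L$ as $t\to0$. Thus $\chi_1=\chi_2$. Since $G$ is doubly transitive, $\chi=\bar\chi\ge\delta$.

Now let $v$ be tame. Then $e^{-\lambda^2|v|^2}\ge\chi\ge\delta$ in $\mathscr L$ for every $\lambda$. This forces $\|v\|\to0$.
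\end{proof}

\begin{proof}[Proof of Proposition~\ref{main1}]
Let $f=\rho_1^{(1,k+1,k+2)}$. This function is $G_1$-invariant and $1$-Lipschitz. For a bounded field $v$, Lemma~\ref{null} gives
\[
\int\langle\nabla P_{2t}f,v\rangle=\int\langle\nabla P_tf,Q_tv\rangle\to0.
\]
By Lemma~\ref{const}, $P_{2t}f_1=P_{2t}f_2$ in $\mathscr L$ for all $t>0$. So $f_1=f_2$.

Note that $\rho_1^\sigma=\rho_1^{\sigma^{-1}}$. Conjugating in $\Alt_{k+2}$, we see that $\|\rho_1^\sigma-\rho_1^{\sigma'}\|\to0$ uniformly for $3$-cycles with two common letters, and then for all pairs of $3$-cycles. Let $\bar\rho(x)$ be the mean of $\rho_1^\sigma(x)$ over the $3$-cycles in $G$. It follows that the corresponding variance tends to $0$ in $L^1$.

Apply Lemma~\ref{cluster} with $s=1$ and $\epsilon=1/10$. For $x$ in a set of measure $\ge4/5$, at least half of the indices have the property stated there. For such $x$, a fixed positive proportion of all $3$-cycles satisfy $\rho_1^\sigma(x)\le1/10$. Therefore $\lim\int\bar\rho\le1/10+1/5$. This contradicts \eqref{eq:norm}.

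The last assertion of the proposition follows from Example~\ref{ex:CY}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that $X$ is not of general type. Let $X\dashrightarrow Z$ be the maximal rationally connected fibration if $X$ is uniruled, and the Iitaka fibration otherwise. Then $\dim Z<\dim X$, and by our assumption Proposition~\ref{main1} applies to a very general fiber. So $\Alt_k$ acts faithfully on $Z$, and we conclude by induction on the dimension.
\end{proof}

\section{Examples}\label{sect:ex}

\begin{example}[see \cite{EJM}]\label{ex:X}
The variety $X_{k,m}$ is a smooth complete intersection of dimension $n=k-m-1$ with canonical class $\OOO(m(m+1)/2-k)$. It is a Fano variety if and only if $k>m(m+1)/2$, and this is the inequality of \ref{main2}(i). A transposition fixes the divisor $x_i=x_j$, and $\Cl(X_{k,m})\simeq\mathbb Z$ for $n\ge3$. Thus the bound in \ref{main2}(i) is attained.
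\end{example}

\begin{example}\label{ex:CY}
The group $\Sym_{n+2}$ acts faithfully on $\PP^n$ and on the Fermat hypersurface of degree $n+2$ in $\PP^{n+1}$, which is a Calabi--Yau variety. The group $\Sym_n$ acts faithfully on the $n$-th power of an elliptic curve. So Proposition~\ref{main1} is asymptotically sharp for each of these three types of varieties.
\end{example}

\section{Actions with reflections}\label{sect:refl}
In this section we prove Proposition~\ref{main2}. Put $G=\Sym_k$ and $m=k-n-1$. We may assume that $m\ge3$, so $k\ge7$. Assertion (i) then means that $k>m(m+1)/2$.

All degrees are computed on a general complete intersection curve of pluri-anticanonical divisors. Let $D_{ij}$ be the sum of the prime divisors fixed pointwise by $(ij)$, and put $d=\deg D_{ij}>0$. The pointwise stabilizer of a prime divisor is cyclic, so different $D_{ij}$ have no common components.

\begin{lemma}\label{Ou}
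Let $\FFF\subset T_X$ be the foliation defined by a non-constant rational map. Then $\deg(T_X/\FFF)>0$.
\end{lemma}

\begin{proof}
We use a theorem of Ou \cite{Ou}. If $(Y,B)$ is a $\QQ$-factorial log canonical projective pair with $-(K_Y+B)$ nef and $\FFF$ is algebraically integrable, then $K_\FFF-K_Y-B^{\rm ver}$ is pseudo-effective. Here $B^{\rm ver}$ is the vertical part of $B$. Take for $Y$ a small $\QQ$-factorialization of $X$. Since $-K_Y$ is nef and big, there is a klt boundary $B\sim_\QQ-K_Y$ with $B^{\rm ver}\ne0$.
\end{proof}

\begin{lemma}\label{pencil}
For distinct indices, the divisors $D_{ij}+D_{lh}$, $D_{il}+D_{jh}$, $D_{ih}+D_{jl}$ lie in a pencil. If $\rk\Cl(X)<k-1$, then so do $D_{ij}$, $D_{il}$, $D_{jl}$.
\end{lemma}

\begin{proof}
The permutation representation of $G$ on pairs is the sum of irreducible representations of dimensions $1$, $k-1$ and $k(k-3)/2$. The last one consists of the vectors $(\gamma_{ij})$ with $\sum_j\gamma_{ij}=0$ for all $i$. By our assumption on $\Cl(X)$, for every integral vector $\gamma$ of this kind the divisor $\sum\gamma_{ij}D_{ij}$ is the divisor of a function $f_\gamma$. If $(ij)$ preserves $\gamma$, then it multiplies $f_\gamma$ by $(-1)^{\gamma_{ij}}$, as one sees along $D_{ij}$.

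Let $g=(12)(34)$, and put
\[
\gamma=[13]+[24]-[12]-[34],\qquad\gamma'=[13]+[56]-[15]-[36].
\]
The vector $\gamma-\gamma'-g\gamma'$ is preserved by $(12)$ and $(34)$, and it has coefficient $-1$ at $[12]$ and at $[34]$. Since $f_{\gamma'}\cdot gf_{\gamma'}$ is $g$-invariant, so is $f_\gamma$.

Let $a,b,c$ be sections defining our three linearly equivalent divisors for the indices $1,2,3,4$. By the above and by symmetry, $\Sym_4$ acts on their ratios through $\Sym_3$. Projective representations of $\Sym_3$ lift to linear ones, so after scaling we may assume that $\Sym_3$ permutes $(a:b:c)$. A component of $\{c=0\}$ is fixed by a transposition that sends the local parameter $c/a$ to $c/b$. Hence $a+b=0$ on this component. Thus $a+b+c$ vanishes on all three divisors, and so it is zero for degree reasons.

If $\rk\Cl(X)<k-1$, then all the $D_{ij}$ are linearly equivalent, and the last argument applies to $D_{12}$, $D_{13}$, $D_{23}$.
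\end{proof}

\begin{proof}[Proof of Proposition~\ref{main2}\textup{(i)}]
Put $x_1=\infty$, $x_2=0$, $x_3=1$. For $l\ge4$, Lemma~\ref{pencil} gives a unique function $x_l$ such that the formula
\[
\dv(x_l-x_h)=D_{lh}-D_{1l}-D_{1h}+D_{12}+D_{13}-D_{23}
\]
holds for $h=2,3$. For $l,h\ge4$ the transposition $(lh)$ exchanges $x_l$ and $x_h$. This gives the inequality $\ge$ in the same formula, and equality follows by comparing degrees. So the cross-ratios of the $x_i$ define the pencils of Lemma~\ref{pencil}, and they are permuted by $G$ in the standard way.

Hence over an invariant open set $U$, whose complement has codimension $\ge2$, there is an equivariant $\PP^1$-bundle $\pi\colon\PP(E)\to U$ with sections $x_1,\dots,x_k$. The sections $x_i$ and $x_j$ meet only over $D_{ij}$, and transversally. Over the general curve we have $x_i\cdot x_j=d$ for $i\ne j$, and therefore also $x_i^2=d$.

The bundle $\SSS=\pi_*\OOO(\sum x_i)$ is a twist of the $k$-th symmetric power of $E$. It has rank $k+1$ and degree $\binom{k+1}2d$. The quotient $\SSS/\OOO$ parametrizes the first order deformations of the divisor $\sum x_i$ in a fiber.

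If $E$ is semistable, put $\mathfrak g=\pi_*T_{\PP(E)/U}$. Otherwise the maximal destabilizing subsheaf gives a $G$-invariant section $z$ of $\pi$, after shrinking $U$ in codimension $2$. In this case let $\mathfrak g$ consist of the vertical fields vanishing on $z$. In both cases $\mathfrak g$ is a subbundle of $\SSS/\OOO$, and we have the Kodaira--Spencer map
\[
T_U\longrightarrow(\SSS/\OOO)/\mathfrak g.
\]
Its kernel $\FFF$ is the foliation of the induced map to $M_{0,k}$ or $M_{0,k+1}$. Let $\TTT\subset\SSS$ be the preimage of the saturation of its image.

At a general point of $D_{ij}$, let $\nu$ be the tangent vector on which $(ij)$ acts by $-1$. It does not lie in $\FFF$, because a cross-ratio has a simple zero along $D_{ij}$. On the other hand, it is killed by the Kodaira--Spencer map. Indeed, in the trivialization given by three other sections, the divisor $\sum x_i$ and the section $z$ are given by $(ij)$-invariant functions. So the determinant of the map from $T_U/\FFF$ to the saturated image vanishes on every $D_{ij}$. By Lemma~\ref{Ou},
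\begin{equation}\label{eq:deg}
\deg\TTT>\deg\mathfrak g+\binom k2d.
\end{equation}

\noindent\textbf{Case where $E$ is semistable.}
Then $\SSS$ is semistable of slope $kd/2$, $\deg\mathfrak g=0$ and $\rk\TTT\le n+4$. By \eqref{eq:deg} we have $n+4>k-1$. So $m=3$ and $k\ge7>m(m+1)/2$.

\smallskip\noindent\textbf{Case where $E$ is unstable.}
Put $a=-z^2>0$ and $b=z\cdot x_i\ge0$. The equality $(x_i-z)^2=0$ gives $d=a+2b$. Also $\deg\mathfrak g=a$. The filtration of $\SSS$ by the order of vanishing at $z$ has quotients of degrees $kb+ja$, $0\le j\le k$.

Let $t$ be a coordinate on the generic fiber with $z=\infty$. Then $\TTT$ contains the functions $1$ and $\sum(t-x_i)^{-1}$, which have orders $0$ and $1$ at $z$. As $\rk\TTT\le n+3$, at least $m-1$ orders $j\ge2$ do not occur in $\TTT$. Hence
\[
\deg\TTT\le\binom{k+1}2d-\sum_{j=2}^m(kb+ja).
\]
Together with \eqref{eq:deg}, this gives
\[
a\big(k-m(m+1)/2\big)>(m-3)kb\ge0.
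\]
This proves the bound. It is attained by Example~\ref{ex:X}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main2}\textup{(ii)}]
Put $x_1=0$ and $x_2=1$. As above, the second part of Lemma~\ref{pencil} gives functions $x_l$ with $\dv(x_l-x_h)=D_{lh}-D_{12}$. Subtracting their mean, we obtain an equivariant rational map
\[
\varphi\colon X\dashrightarrow\Big\{\sum x_i=0\Big\}\subset\PP^{k-1},
\]
under which $D_{ij}$ is the pull-back of the hyperplane $x_i=x_j$. Let $r$ be the dimension of the image and let $\FFF$ be the foliation of $\varphi$.

Let $s_j=\sum x_i^j$, $j\in I$, be a transcendence basis of the homogeneous coordinate ring of the image. Then $|I|=r+1\le n+1$. The contraction of $\bigwedge_{j\in I}ds_j$ with the Euler field gives a non-zero section of
\[
\det(T_X/\FFF)^{\vee}\otimes\OOO\Big(\sum_{j\in I}j\cdot D_{12}\Big).
\]
It is killed by the vectors $\nu\notin\FFF$, so it vanishes on all the $D_{ij}$. By Lemma~\ref{Ou}, $\sum_{j\in I}j>\binom k2$. But $k=m(m+1)/2+1$, and so
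\[
(m+1)+\dots+k=\binom k2+1.
\]
Hence $I=\{m+1,\dots,k\}$ and $r=n$. A non-zero $s_j$ could be completed to such a basis, so $s_j=0$ for $j\le m$. Thus $\varphi$ is a generically finite map onto $Z=X_{k,m}$.

Let $\tilde\varphi\colon\tilde X\to Z$ be an equivariant resolution of $\varphi$. The trace gives a splitting $\tilde\varphi_*\omega_{\tilde X}=\omega_Z\oplus\mathscr E$. Put
\[
c(t)=\sum(-1)^i\dim H^i(Z,\mathscr E(t))^G.
\]
Since $\tilde X$ and $Z$ are rationally connected, the Grauert--Riemenschneider theorem gives $c(0)=0$. For $t\ge1$ the higher cohomology vanishes by the Kawamata--Viehweg theorem.

An invariant section of $\omega_{\tilde X}(t)$ vanishes on every $D_{ij}$, because along this divisor $(ij)$ acts by $-1$ on the canonical bundle and trivially on $\OOO(1)$. As $\deg K_X<0$, such a section is zero for $t\le\binom k2$. Thus $c(t)=0$ for $0\le t\le\binom k2$.

The invariants $s_{m+1},\dots,s_k$ have no common zeros on $Z$. Their Koszul complex gives a linear recurrence of order $\binom k2+1$ for $c(t)$. So $c(t)=0$ for all $t\ge0$. Since $G$ acts generically freely on $Z$, this implies $\rk\mathscr E=0$. Therefore $\varphi$ is birational.
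\end{proof}

\end{document}
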